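\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{Sumsets in perfect powers and multiplicative subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the higher power version of a question of Erd\H{o}s and Moser. We show that if $d$ is composite and the sum of any two distinct elements of $A\subset\{1,\ldots,N\}$ is a perfect $d$-th power, then $|A|\leq(\log N)^{1/3+o(1)}$. The proof replaces Gallagher's larger sieve by a determinant, which transfers a bound modulo primes to the integers with no loss in the exponent. To supply that bound, we show that if $A+B$ lies in a proper subgroup of $\F_p^*$ of order $t$, then $\min\{|A|,|B|\}\leq t^{1/3+o(1)}$. This improves the exponent $2/5$ recently obtained by Cochrane.
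\end{abstract}

\maketitle

\section{Introduction}

In this paper $p$ always denotes an odd prime. For a divisor $d\geq2$ of $p-1$, let $S_d=\{x^d:x\in\F_p^*\}$ be the subgroup of index $d$ in $\F_p^*$. We write $A+B=\{a+b:a\in A,\ b\in B\}$ for the \emph{sumset} of $A$ and $B$, and $A\hat{+}A=\{a+a':a,a'\in A,\ a\neq a'\}$ for the \emph{restricted sumset} of $A$. A subscript on $\ll$ lists the parameters on which the implied constant may depend.

A question of Erd\H{o}s \cite{E63} and Moser asks whether there are arbitrarily large sets of integers $A$ such that $A\hat{+}A$ consists of perfect squares. The expected answer is no, for squares and for $d$-th powers with any fixed $d\geq2$, and this would follow from the uniformity conjecture for rational points on curves \cite{CHM}. The unconditional bounds depend on the size of the elements. For $A\subset\{1,\ldots,N\}$, Rivat, S\'ark\"ozy and Stewart \cite{RSS99} proved that $|A|\ll\log N$ in the case of squares. Gyarmati \cite{G01} obtained a bound of the same order for sumsets in $d$-th powers, and Yip \cite[Theorem 1.8]{Y23} showed that $|A|\leq(2+o(1))\frac{\phi(d)}{d}\log N$. Our main result lowers the power of $\log N$ to $1/3+\eps$ for every composite exponent, and in particular for fourth powers.

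\begin{thm}\label{thm:main}
Let $d\geq4$ be composite, let $\eps>0$, and let $N\geq2$. If $A,B\subset\{1,\ldots,N\}$ and every element of $A+B$ is a perfect $d$-th power, then
$$
\min\{|A|,|B|\}\ll_{d,\eps}(\log N)^{1/3+\eps}.
$$
In particular, if every element of $A\hat{+}A$ is a perfect $d$-th power, then $|A|\ll_{d,\eps}(\log N)^{1/3+\eps}$.
\end{thm}

The approach of \cite{Y23} has two steps. One first bounds sumsets in $S_d\cup\{0\}$, and then combines the information from different primes by Gallagher's larger sieve \cite{G71}. The sieve turns a local bound $p^\theta$ into the global bound $(\log N)^{\theta/(1-\theta)}$. The best local exponent in the literature is $\theta=2/5$, due to Cochrane \cite{C26}, and it yields $(\log N)^{2/3}$ in this way.

We improve both steps. For the second, we use the determinant of the matrix formed by the $m$-th roots of the sums $a+b$, where $m$ is a prime factor of $d$. This is in the spirit of the determinant method of Bombieri and Pila \cite{BP89} and of Heath-Brown \cite{HB02}. When $d$ is composite, it turns the local bound $p^\theta$ into $(\log N)^\theta$; see Proposition~\ref{prop:transfer}. For the first step, we prove the following theorem.

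\begin{thm}\label{thm:local}
Let $k\geq2$, and let $d\geq2$ be a divisor of $p-1$. If $A,B\subset\F_p$ and $A+B\subset S_d\cup\{0\}$, then
$$
\min\{|A|,|B|\}\ll_k|S_d|^{k/(3k-1)}.
$$
\end{thm}

Under the same hypothesis, Hanson and Petridis \cite{HP} used Stepanov's method to prove that $|A||B|\leq|S_d|+|A\cap(-B)|$. The study of the extremal case of such inequalities led to Kalmynin's proof \cite{K25} of S\'ark\"ozy's conjecture, and to the classification of the proper subgroups of $\F_p^*$ that are sumsets \cite{RT26} or restricted sumsets \cite{YY26}. Cochrane \cite[Proposition 1.3]{C26} broke the square-root barrier by proving $\min\{|A|,|B|\}<10|S_d|^{2/5}$. Up to the constant, this is the case $k=2$ of Theorem~\ref{thm:local}. Taking $k$ large gives the next corollary, whose first part sharpens the square-root bound of \cite[Theorem 1.6]{Y23} for large $|S_d|$.

\begin{cor}\label{cor:clique}
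Let $\eps>0$. If $A\subset\F_p$ and $A\hat{+}A\subset S_d\cup\{0\}$, then $|A|\ll_\eps|S_d|^{1/3+\eps}$. If $p\equiv1\pmod4$, then the Paley graph of order $p$ has clique number $O_\eps(p^{1/3+\eps})$.
\end{cor}

Our proof of Theorem~\ref{thm:local} owes much to \cite{C26}. From there we take the idea of multiplying several powers $(x+b)^T$ together with monomials in the shifts, and the plan of extracting a differential relation of low degree, examining it at the points $x=-b$, and finishing with a Wronskian. Wronskians of such products appear earlier in work of Vyugin and Shkredov \cite{VS12}. Two changes allow us to pass from two factors to any number. We take the points of $B$ with high multiplicity, and we replace an exact nonvanishing statement by an approximate rank bound, which can be proved by induction on the number of factors.

These results fall short of what is conjectured. We do not bound $|A|$ independently of $N$, and we do not reach the expected bound $p^\eps$ in Theorem~\ref{thm:local}. For prime exponents, including the original case of squares, our arguments give only $(\log N)^{1/2+\eps}$; see Remark~\ref{rem:prime}.

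\subsection*{Outline of the paper}
Section~\ref{sec2} collects three lemmas of a classical kind. Section~\ref{sec3} contains the proofs of Theorem~\ref{thm:local} and Corollary~\ref{cor:clique}. In Section~\ref{sec4} we pass from finite fields to the integers and prove Theorem~\ref{thm:main}.

\section{Background}\label{sec2}

We write $(z)_j=z(z-1)\cdots(z-j+1)$, with $(z)_0=1$.

\subsection{Wronskians}

\begin{lem}\label{lem:Wronskian}
Let $f_1,\ldots,f_s\in\F_p[x]$ be linearly independent and of degree less than $D$, where $D\leq p$. Then $W=\det(f_h^{(j)})_{1\leq h\leq s,\,0\leq j<s}$ is nonzero and has degree less than $sD$. If $z\in\F_p$ and the span of the $f_h$ contains $\sigma$ independent multiples of $(x-z)^n$, then $W$ vanishes at $z$ to order at least $\sigma(n-s+\sigma)$.
\end{lem}

\begin{proof}
The degree bound is clear. A change of basis multiplies $W$ by a nonzero constant. For a basis of monic polynomials with distinct degrees $d_h<p$, the coefficient of $x^{\sum d_h-\binom s2}$ in $W$ is $\det((d_h)_j)=\prod_{h<h'}(d_{h'}-d_h)\neq0$. For a basis with orders of vanishing $o_1<\cdots<o_s$ at $z$, each term of $W$ vanishes to order at least $\sum_h(o_h-h+1)$. Every summand is nonnegative, and the last $\sigma$ of them are at least $n-s+\sigma$.
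\end{proof}

\subsection{A multiplicity estimate in two variables}

The next lemma is a simple relative of Dyson's lemma \cite{D47}. The case $\mu=1$ is essentially the bound of Guruswami and Kopparty \cite{GK16} that is used in \cite{C26}.

\begin{lem}\label{lem:Dyson}
Let $\mu,E,D,n$ be positive integers with $\mu\leq E\leq p$, $D\leq p$ and $n\geq4E$. Let $B\subset\F_p$ satisfy $|B|\mu\geq8E$. Suppose that a nonzero $c\in\F_p[x,y]$ with $\deg_xc<D$ and $\deg_yc<E$ lies in the ideal $((x+y)^n,(y-b)^\mu)$ for every $b\in B$. Then
$$
|B|\mu n\leq8DE.
$$
\end{lem}

\begin{proof}
Write $c=\sum_{h=1}^sf_h(x)g_h(y)$, where the $f_h$ are linearly independent of degree less than $D$, and the $g_h$ are linearly independent of degree less than $E$. Then $1\leq s\leq E$. For $b\in B$, let $\sigma_b$ be the dimension of the span of the $g_h$ modulo $(y-b)^\mu$.

By Lemma~\ref{lem:Wronskian}, the Wronskian of the $g_h$ vanishes at $b$ to order at least $(s-\sigma_b)(\mu-\sigma_b)$. If $\sigma_b\leq\min\{s,\mu\}/2$, this is at least $s\mu/4$, which can happen for at most $4E/\mu\leq|B|/2$ points $b$. Hence
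\begin{equation}\label{eq:sigma}
\sum_{b\in B}\sigma_b\geq\frac{|B|\min\{s,\mu\}}{4}\geq\frac{|B|s\mu}{4E}.
\end{equation}

Now fix $b\in B$. Since $x+y=(x+b)+(y-b)$, the polynomial $c$ lies in $((x+b)^{n-\mu},(y-b)^\mu)$. Change bases so that $g_1,\ldots,g_{\sigma_b}$ are independent modulo $(y-b)^\mu$ and the other $g_h$ vanish modulo $(y-b)^\mu$. Then $f_1,\ldots,f_{\sigma_b}$ are multiples of $(x+b)^{n-\mu}$. So the Wronskian of the $f_h$ vanishes at $-b$ to order at least $\sigma_b(n-\mu-s)\geq\sigma_bn/2$. It follows that $\sum_b\sigma_b\leq2sD/n$, and comparison with \eqref{eq:sigma} proves the lemma.
\end{proof}

\subsection{A nonvanishing determinant}

We also need a well-known fact about real powers.

\begin{lem}\label{lem:Rolle}
Let $0<a_1<\cdots<a_n$ and $0<b_1<\cdots<b_n$ be real numbers, and let $\gamma$ be a real number that is not an integer. Then $\det\big((a_i+b_j)^\gamma\big)\neq0$.
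\end{lem}

\begin{proof}
It suffices to show that $F(x)=\sum_{j=1}^nc_j(x+b_j)^\gamma$ has at most $n-1$ positive zeros whenever the real numbers $c_j$ are not all zero. We use induction on $n$, for all non-integers $\gamma$ at once. If $c_j=0$ for all $j<n$, then $F$ has no positive zero. Otherwise
$$
\frac{d}{dx}\,\frac{F(x)}{(x+b_n)^\gamma}=\frac{\gamma}{(x+b_n)^{\gamma+1}}\sum_{j<n}c_j(b_n-b_j)(x+b_j)^{\gamma-1}
$$
has at most $n-2$ positive zeros, and Rolle's theorem finishes the proof.
\end{proof}

\section{Upper bounds for sumsets in $S_d\cup\{0\}$}\label{sec3}

The proof of Theorem~\ref{thm:local} compares two estimates for the dimension of one vector space. The upper bound uses the set $A$ and the hypothesis on $A+B$. The lower bound holds for any large set $B$.

\subsection{The auxiliary space}

Fix $k\geq2$, positive integers $\beta,\mu,E,T$, and pairwise disjoint sets $B_1,\ldots,B_k\subset\F_p$ of size $\beta$. Put
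$$
g_i(y)=\prod_{b\in B_i}(y-b),\qquad R=\F_p[y_1,\ldots,y_k]/\big(g_1(y_1)^\mu,\ldots,g_k(y_k)^\mu\big).
$$
Let $V\subset R$ be the $\F_p$-span of the coefficients of the polynomials
$$
y_2^{h_2}\cdots y_k^{h_k}\prod_{i=1}^k(x+y_i)^T\in R[x],\qquad0\leq h_2,\ldots,h_k<E.
$$

\begin{prop}\label{prop:upper}
Let $t=|S_d|$ and $T=t+\mu+E$. Suppose that $A\subset\F_p$ satisfies $A+B_i\subset S_d\cup\{0\}$ for all $i$, and that $|A|E>kT$. Then
$$
\dim V\leq(k\mu+1)(2E)^k.
$$
\end{prop}

\begin{proof}
For $a\in A$, put $v_a=\prod_i(a+y_i)^{t+\mu}\in R$. If $b\in B_i$, then $(a+b)^{t+1}=a+b$, so
$$
(a+y_i)^{t+\mu}\equiv\sum_{j<\mu}\binom{t+\mu}{j}(a+b)^{\mu-j}(y_i-b)^j\pmod{(y_i-b)^\mu}.
$$
This is the observation underlying \cite{HP}. By the Chinese remainder theorem, there is $Q_i\in R[X]$ of degree at most $\mu$ such that $(a+y_i)^{t+\mu}=Q_i(a)$ in $R$ for every $a\in A$. Thus all the $v_a$ lie in the span $V_0$ of the coefficients of $Q_1\cdots Q_k$, and $\dim V_0\leq k\mu+1$.

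The polynomial $P(x)=\prod_i(x+y_i)^T$ has degree $kT<|A|E$. By Hermite interpolation, its coefficients are $\F_p$-linear combinations of its Taylor coefficients of order less than $E$ at the points of $A$. Such a Taylor coefficient at $a$ is the product of $v_a$ and a polynomial of degree at most $E$ in each $y_i$. Therefore $V$ lies in the sum of the spaces $y_1^{h_1}\cdots y_k^{h_k}V_0$ with $0\leq h_1,\ldots,h_k<2E$.
\end{proof}

In the other direction, $V$ fills a positive proportion of $R$ once $T$ is large enough.

\begin{prop}\label{prop:lower}
There is a constant $\gamma_k>0$, depending only on $k$, with the following property. Suppose that $\mu\leq E$, that $\beta\mu=LE$ where $L$ is a multiple of $2^{24k}k$, and that
$$
L^kE\leq T<p-L^kE.
$$
Then $\dim V\geq\gamma_k(LE)^k$.
\end{prop}

The next two subsections prove Proposition~\ref{prop:lower}.

\subsection{Differential operators}

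Let $1\leq i\leq k$ and $r_i=E^{i-1}$. To each $(b_1,\ldots,b_i)\in B_1\times\cdots\times B_i$ and each choice of $0\leq\nu_1,\ldots,\nu_i<\mu$ we attach a vector $f\in\F_p[x]^{r_i}$. Its coordinates are indexed by $0\leq h_2,\ldots,h_i<E$, and the corresponding coordinate is the coefficient of $\prod_{j\leq i}(y_j-b_j)^{\nu_j}$ in the Taylor expansion of
$$
y_2^{h_2}\cdots y_i^{h_i}\prod_{j\leq i}(x+y_j)^T.
$$
We call these the \emph{standard vectors} of level $i$, and denote their $\F_p$-span by $U_i$. Consider the matrix with one row for each standard vector of level $k$, listing all the coefficients of all its coordinates. Its row space is isomorphic to $U_k$. By the Chinese remainder theorem, its column space is isomorphic to $V$. Hence
\begin{equation}\label{eq:dual}
\dim V=\dim U_k.
\end{equation}

A standard vector $f$ of level $i$ has degree at most $iT$ and is divisible by $\prod_{j\leq i}(x+b_j)^{T-\mu}$. So if $\mu\leq J\leq T-\mu$, then for $0\leq m<J$ we can write
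\begin{equation}\label{eq:factor}
f^{(m)}=v_m\prod_{j\leq i}(x+b_j)^{T-\mu-J},\qquad v_m\in\F_p[x]^{r_i},\quad\deg v_m\leq2kJ.
\end{equation}
Let $\rho_i(J)$ be the rank over $\F_p(x)$ of the matrix with rows $(f,f',\ldots,f^{(J-1)})$, where $f$ runs over the standard vectors of level $i$. Clearly $\rho_i(J)\leq r_iJ$ and $\rho_i(J)\leq\dim U_i$.

We first show that if this rank is nearly maximal, then it remains nearly maximal at all but boundedly many points.

\begin{lem}\label{lem:specialize}
Let $\mu\leq J\leq T-\mu$, and let $\eta>0$ be such that $\eta J$ is an integer. Suppose that $\rho_i(J)\geq(1-\eta)r_iJ$. Then for all but at most $2k/\eta^2$ elements $b\in\F_p\setminus(B_1\cup\cdots\cup B_i)$, the image of $U_i$ in $(\F_p[x]/(x+b)^J)^{r_i}$ has codimension at most $3\eta r_iJ$.
\end{lem}

\begin{proof}
Write $r=r_i$ and $\rho=\rho_i(J)$. Choose a nonzero $\rho\times\rho$ minor $\Delta$ of the matrix defining $\rho$. The standard vectors giving its rows span a subspace $U\subset U_i$ of dimension $\rho$. By \eqref{eq:factor}, $\Delta$ has at most $2kJ\rho\leq2krJ^2$ zeros outside $-(B_1\cup\cdots\cup B_i)$, counted with multiplicity.

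Let $\sigma_b$ be the dimension of the space of vectors in $U$ that are divisible by $(x+b)^{(1+\eta)J}$. After a constant change of basis, $\sigma_b$ rows of the minor are divisible by $(x+b)^{\eta J}$. So $\Delta$ vanishes at $-b$ to order at least $\sigma_b\eta J$, and $\sigma_b\geq\eta rJ$ for at most $2k/\eta^2$ of the elements $b$ under consideration. For any other $b$, the image of $U$ modulo $(x+b)^{(1+\eta)J}$ has dimension at least $(1-2\eta)rJ$, and hence codimension at most $3\eta rJ$. Reducing further modulo $(x+b)^J$ does not increase the codimension.
\end{proof}

Write $\partial=\partial/\partial x$. We use operators $\Psi=\sum_{m\leq j}c_m\cdot\partial^m$ whose coefficients $c_m$ are vectors. Such an operator sends a vector $f$ to the scalar $\sum_mc_m\cdot f^{(m)}$, where the dot is the usual scalar product. The following lemma restricts the top coefficient of an operator that annihilates $(x+y)^TU$.

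\begin{lem}\label{lem:top}
Let $b\in\F_p$ and $O=\F_p[y]/(y-b)^\mu$. Let $n\geq1$ and $j\geq0$ satisfy $j+n\leq T<p-2n$. Let $U\subset\F_p[x]^r$ be a subspace whose image in $(\F_p[x]/(x+b)^{4n})^r$ has codimension $\kappa$. Consider the operators $\Psi=\sum_{m\leq j}c_m\cdot\partial^m$ with $c_m\in O[x]^r$ such that
\begin{equation}\label{eq:kill}
\Psi\big((x+y)^Tf\big)=0\quad\text{in }O[x]\quad\text{for all }f\in U.
\end{equation}
Then the residues of their coefficients $c_j$ modulo $(x+y)^n$ form an $\F_p$-space of dimension at most $4\mu\kappa$.
\end{lem}

\begin{proof}
Put $\xi=x+y$, so that $O[x]=O[\xi]$ and $\partial=\partial/\partial\xi$. Put $j'=j+n-1$. An operator of order at most $j'$ can be written as $\Psi=\sum_{m\leq j'}\sum_{l\geq0}\xi^lc_{m,l}\cdot\partial^m$ with $c_{m,l}\in O^r$. Define an $O$-linear map $M_\Psi:O[\xi]^r\to O[\xi]$ by $\Psi(\xi^Tf)=\xi^{T-j'}M_\Psi(f)$. For $e\in O^r$ and $u\geq0$, we have
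\begin{equation}\label{eq:M}
M_\Psi(\xi^ue)=\sum_{m,l}(c_{m,l}\cdot e)\,(T+u)_m\,\xi^{u+l+j'-m}.
\end{equation}
Thus $M_\Psi$ induces a map $\overline M_\Psi:(O[\xi]/\xi^{4n})^r\to O[\xi]/\xi^{4n}$, which depends linearly on $\Psi$.

If $\Psi$ satisfies \eqref{eq:kill}, then $\overline M_\Psi$ factors through the quotient $Q$ of $(O[\xi]/\xi^{4n})^r$ by the $O$-span of $U$. The space $Q/(y-b)Q$ has dimension $\kappa$, so by Nakayama's lemma $Q$ is generated over $O$ by $\kappa$ elements. Therefore these maps $\overline M_\Psi$ lie in an $\F_p$-space of dimension at most $4n\mu\kappa$.

Now let $\Psi_1,\ldots,\Psi_\lambda$ have order at most $j$ and satisfy \eqref{eq:kill}, and suppose that their coefficients of $\partial^j$ are $\F_p$-independent modulo $\xi^n$. The $\lambda n$ operators $\partial^h\Psi_s$, with $0\leq h<n$ and $1\leq s\leq\lambda$, have order at most $j'$ and satisfy \eqref{eq:kill}. We claim that $\overline M_\Psi\neq0$ for every nontrivial $\F_p$-linear combination $\Psi$ of them. This gives $\lambda n\leq4n\mu\kappa$, as required.

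Let $h$ be the largest exponent that occurs in the combination. The coefficient of $\partial^{j+h}$ in $\Psi$ is nonzero modulo $\xi^n$, so $c_{j+h,l}\cdot e\neq0$ for some $l<n$ and some coordinate vector $e$. Put $w=l+j'-(j+h)$, so that $0\leq w\leq2n-2$, and put $m_0=\max\{0,j'-w\}$. By \eqref{eq:M}, the coefficient of $\xi^{u+w}$ in $M_\Psi(\xi^ue)$ is
$$
(T+u)_{m_0}\sum_{m=m_0}^{j'}(c_{m,\,w-j'+m}\cdot e)\,(T+u-m_0)_{m-m_0}.
$$
For $0\leq u\leq2n$, the first factor is a nonzero element of $\F_p$, because $m_0\leq T$ and $T+u<p$. The sum is a polynomial in $u$ with coefficients in $O$ and degree at most $w$. It is nonzero, because the falling factorials in it are monic of distinct degrees and the term with $m=j+h$ is nonzero. So it cannot vanish at all of the $2n+1$ distinct elements $0,1,\ldots,2n$ of $\F_p$. Since $u+w<4n$ for these $u$, the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

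\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Define
$$
\eta_i=2^{-1-12(k-i)}\quad(1\leq i\leq k),\qquad J_1=LE,\qquad J_{i+1}=\frac{\eta_{i+1}L}{512k}\,J_i\quad(1\leq i<k).
$$
Each ratio $J_{i+1}/J_i$ is an integer between $1$ and $L/2$. So every $J_i$ is a multiple of $LE$, every $\eta_iJ_i$ is an integer, and
\begin{equation}\label{eq:sizes}
J_i\leq L^iE,\qquad\mu\leq J_i\leq\tfrac12L^kE\leq T-\mu.
\end{equation}
We show by induction on $i$ that
\begin{equation}\label{eq:induction}
\rho_i(J_i)\geq(1-\eta_i)r_iJ_i.
\end{equation}
For $i=k$, this and \eqref{eq:dual} give $\dim V\geq E^{k-1}J_k/2$, which is the proposition with $\gamma_k=\frac12\prod_{i=2}^k\frac{\eta_i}{512k}$.

For $i=1$, a linear relation among the columns of the matrix defining $\rho_1(J_1)$ consists of $c_m\in\F_p(x)$ such that $g_1(y)^\mu$ divides
$$
\sum_{m<J_1}c_m\partial^m(x+y)^T=(x+y)^{T-J_1+1}\sum_{m<J_1}c_m(T)_m(x+y)^{J_1-1-m}
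$$
in $\F_p(x)[y]$. The factor $x+y$ is coprime to $g_1(y)$, and the last sum has degree less than $J_1=\beta\mu$ in $y$. So that sum is zero. As $(T)_m\neq0$ in $\F_p$, all the $c_m$ vanish, and $\rho_1(J_1)=J_1$.

Suppose now that \eqref{eq:induction} holds for some $i<k$ and fails for $i+1$. We abbreviate $r_i,J_i,\eta_i$ to $r,J,\eta$, and $r_{i+1},J_{i+1},\eta_{i+1}$ to $r',J',\eta'$. Put $n=J/4$ and $D=LJ/128$. Then
$$
r'=rE,\qquad\eta'=2^{12}\eta,\qquad2kJ'=\eta'D/2.
$$
We reach a contradiction in three steps.

(1) \emph{There are many relations of low degree.} Consider the operators $\Psi=\sum_{m<J'}c_m\cdot\partial^m$ with $c_m\in\F_p[x]^{r'}$ of degree less than $D$. Put $\rho=\rho_{i+1}(J')<(1-\eta')r'J'$, and choose $\rho$ standard vectors of level $i+1$ whose rows form a basis, over $\F_p(x)$, of the row space of the matrix defining $\rho$. If $\Psi$ annihilates these vectors, then it annihilates $U_{i+1}$. By \eqref{eq:factor}, each of them imposes at most $D+2kJ'$ linear conditions over $\F_p$. So the operators annihilating $U_{i+1}$ form a space of dimension at least
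$$
r'J'D-\rho(D+2kJ')>\eta'r'J'D-2kr'J'^2=\tfrac12\eta'r'J'D.
$$
Filter this space by order. For some $j<J'$, the coefficients $c_j$ of its members of order at most $j$ form a space $\mathcal C$ with
\begin{equation}\label{eq:C}
\dim\mathcal C>\tfrac12\eta'r'D.
\end{equation}

(2) \emph{Their top coefficients are constrained at most points of $B_{i+1}$.} Identify $\F_p[x]^{rE}$ with the vectors in $\F_p[x,y]^r$ of degree less than $E$ in $y$, by reading the index $h_{i+1}$ as the exponent of $y$. By the definition of the standard vectors, $\Psi$ annihilates $U_{i+1}$ precisely when
$$
\sum_mc_m(x,y)\cdot\partial^m\big((x+y)^Tf\big)\equiv0\pmod{(y-b)^\mu}\qquad\text{for all }f\in U_i,\ b\in B_{i+1}.
$$
We have $\beta\geq L\geq4k/\eta^2$. By Lemma~\ref{lem:specialize}, there is $B'\subset B_{i+1}$ with $|B'|\geq\beta/2$ such that, for each $b\in B'$, the image of $U_i$ modulo $(x+b)^{4n}$ has codimension at most $3\eta rJ$. By \eqref{eq:sizes} we have $j+n\leq T<p-2n$, so Lemma~\ref{lem:top} applies. It shows that, for each $b\in B'$, the image of $\mathcal C$ modulo $((x+y)^n,(y-b)^\mu)$ has dimension at most $12\mu\eta rJ$.

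(3) \emph{Some top coefficient vanishes too often.} The sum of these dimensions over $b\in B'$ is at most
$$
16\beta\mu\eta rJ=16\eta r'LJ=2^{11}\eta r'D=\tfrac12\eta'r'D.
$$
By \eqref{eq:C}, some nonzero element of $\mathcal C$ vanishes modulo $((x+y)^n,(y-b)^\mu)$ for every $b\in B'$. We apply Lemma~\ref{lem:Dyson} to one of its nonzero coordinates. This is allowed because $D,E\leq L^kE<p$, $n\geq LE/4\geq4E$ and $|B'|\mu\geq LE/2\geq8E$. We obtain
$$
\frac{LEJ}{8}\leq|B'|\mu n\leq8DE=\frac{LEJ}{16},
$$
which is absurd. This proves \eqref{eq:induction} for $i+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local} and Corollary~\ref{cor:clique}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $t=|S_d|$, so that $2t<p$. Fix a multiple $M$ of $2^{24k}k$, depending only on $k$, with $M>2^k(k+1)/\gamma_k$. Since $\min\{|A|,|B|\}\leq t+1$, we may assume that $t\geq4M^{3k-1}$. Let $L$ be the largest multiple of $M$ with $4L^{3k-1}\leq t$. Then $t<4(2L)^{3k-1}$. Set
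$$
E=L^{2k-1},\qquad\mu=L^k/M,\qquad\beta=ML^k,\qquad T=t+\mu+E.
$$
We have $\mu\leq E$, $\beta\mu=LE$ and $\mu+E\leq L^kE\leq t/4$. In particular, $L^kE\leq T$ and $T+L^kE\leq3t/2<p$.

Suppose that $|A|>kT/E$ and $|B|\geq k\beta$. Choose pairwise disjoint sets $B_1,\ldots,B_k\subset B$ of size $\beta$. Propositions~\ref{prop:upper} and~\ref{prop:lower} give
$$
\gamma_k(LE)^k\leq\dim V\leq(k+1)\mu(2E)^k=\frac{2^k(k+1)}{M}(LE)^k,
$$
contrary to the choice of $M$. Therefore
$$
\min\{|A|,|B|\}\leq\max\{kT/E,\,k\beta\}\ll_kL^k\leq t^{k/(3k-1)},
$$
as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
Choose $k\geq2$ with $k/(3k-1)\leq1/3+\eps$. If $A\hat{+}A\subset S_d\cup\{0\}$, apply Theorem~\ref{thm:local} to two disjoint subsets of $A$ of size $\lfloor|A|/2\rfloor$. A clique in the Paley graph is a set $A\subset\F_p$ with $A-A\subset S_2\cup\{0\}$, so for the second statement apply the theorem to $A$ and $-A$.
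\end{proof}

\section{Applications to sumsets in perfect powers}\label{sec4}

For a set of integers $A$, let $A_p$ be its image in $\F_p$. The following inequality takes the place of the larger sieve.

\begin{prop}\label{prop:transfer}
Let $\ell,m,N\geq2$, and let $\mathcal P$ be the set of primes $p\equiv1\pmod\ell$ for which $(p-1)/\ell$ is coprime to $m$. Suppose that $A,B\subset\{1,\ldots,N\}$ have $n$ elements each, and that $A+B$ consists of perfect $\ell m$-th powers. Then
\begin{equation}\label{eq:transfer}
\sum_{p\in\mathcal P}\big(n-\min\{|A_p|,|B_p|\}\big)\log p\leq2n\log N.
\end{equation}
\end{prop}

\begin{proof}
For $a\in A$ and $b\in B$, let $s_{ab}$ be the positive $m$-th root of $a+b$. It is an integer and a perfect $\ell$-th power, and $s_{ab}\leq\sqrt{2N}\leq N$. By Lemma~\ref{lem:Rolle}, the integer $\Delta=\det(s_{ab})$ is nonzero. Since $n\leq N$, we have $|\Delta|\leq n!\,N^n\leq N^{2n}$.

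Let $p\in\mathcal P$. The residue of $s_{ab}$ lies in $S_\ell\cup\{0\}$, and the map $z\mapsto z^m$ is injective on this set. So $s_{ab}$ modulo $p$ is determined by $a+b$ modulo $p$. The matrix $(s_{ab})$ therefore has at most $|A_p|$ distinct rows and at most $|B_p|$ distinct columns modulo $p$, and its rank over $\F_p$ is at most $\min\{|A_p|,|B_p|\}$. The Smith normal form now shows that $\Delta$ is divisible by $p^{\,n-\min\{|A_p|,|B_p|\}}$. Multiplying over $p\in\mathcal P$ and taking logarithms gives \eqref{eq:transfer}.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After discarding elements, we may assume that $|A|=|B|=n$. As $d$ is composite, there are primes $\ell\leq m$ with $\ell m\mid d$, and $A+B$ consists of perfect $\ell m$-th powers. Let $\mathcal P$ be as in Proposition~\ref{prop:transfer}. If $\ell=m$, then $\mathcal P$ contains every prime $p\equiv1+\ell\pmod{\ell^2}$. If $\ell<m$, then $m$ is odd and $\mathcal P$ contains every prime with $p\equiv1\pmod\ell$ and $p\equiv2\pmod m$. In both cases $\mathcal P$ contains all the primes in a reduced residue class modulo $\ell m$.

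Choose $k\geq2$ so that $\theta=k/(3k-1)\leq1/3+\eps$. For $p\in\mathcal P$ we have $A_p+B_p\subset S_\ell\cup\{0\}$. Hence Theorem~\ref{thm:local} gives $\min\{|A_p|,|B_p|\}\leq Cp^\theta$, where $C$ depends only on $k$. This is at most $n/2$ when $p\leq Q$, where $Q=(n/(2C))^{1/\theta}$. All terms in \eqref{eq:transfer} are nonnegative, so
$$
\sum_{p\in\mathcal P,\ p\leq Q}\log p\leq4\log N.
$$
By the prime number theorem for arithmetic progressions, $Q\ll_d\log N$. Thus $n=2CQ^\theta\ll_{d,\eps}(\log N)^{1/3+\eps}$.

For the statement about $A\hat{+}A$, apply this bound to two disjoint subsets of $A$ of size $\lfloor|A|/2\rfloor$.
\end{proof}

\begin{rem}\label{rem:prime}
The proof uses primes modulo which the sums lie in a proper subgroup and their $m$-th roots are uniquely determined. If $d$ is prime, then $m=d$, and no prime has both properties. In that case we fall back on the larger sieve. For sets of size $n$, the product $\prod_{a<a'}(a'-a)\prod_{b<b'}(b'-b)$ is at most $N^{n^2}$ and is divisible by $p^{\,n-\min\{|A_p|,|B_p|\}}$ for every $p$. So \eqref{eq:transfer} holds for the primes $p\equiv1\pmod d$, with $n^2\log N$ on the right. The argument above then gives $n^{1/\theta}\ll_{d,k}n\log N$. Taking $k$ large, we obtain
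$$
\min\{|A|,|B|\}\ll_{d,\eps}(\log N)^{1/2+\eps}
$$
for every $d\geq2$. We do not know whether Theorem~\ref{thm:main} can be extended unconditionally to prime exponents.
\end{rem}

\end{document}
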